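\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathcal L}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\Aut}{{\sf Aut}}
\newcommand{\Out}{{\sf Out}}
\newcommand{\Alt}{{\sf Alt}}
\newcommand{\End}{{\sf End}}
\newcommand{\cent}[2]{{\sf C}_{#1}(#2)}
\newcommand{\norm}[2]{{\sf N}_{#1}(#2)}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title[Projective geometries of block systems]{Projective geometries of block systems, and a finite modular lattice with no finite representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the finite transitive groups whose block systems form a projective geometry of large dimension over a large non-prime field. Such a group has an abelian socle or is of diagonal type; it is never almost simple. It follows that the characteristic of the geometry can be read off from primitive sections of the group. By gluing geometries of different characteristics we obtain a finite modular lattice that is neither an interval in the subgroup lattice of a finite group nor the congruence lattice of a finite algebra.
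\end{abstract}
\maketitle

\section{Introduction}

The block systems of a transitive group $G$ form a lattice, isomorphic to the interval $[G_\omega,G]$ of subgroups containing a point stabiliser. This paper shows that some finite modular lattices never arise in this way from a finite group, nor as the congruence lattice of any finite algebra.

\begin{theorem}\label{main}
There is a finite modular lattice that is isomorphic neither to an interval in the subgroup lattice of a finite group, nor to an interval in the congruence lattice of a finite algebra.
\end{theorem}

The lattice is easy to describe. Let $\LL_n(q)$ be the lattice of subspaces of $\F_q^n$. We attach a copy of $\LL_{n'}(q')$ along each covering pair at the top or the bottom of $\LL_n(q)$. Here $q$ and $q'$ are large proper powers of different primes, and $n,n'$ are large. Each piece is representable, but the next theorem shows that the pieces cannot be represented together.

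\begin{theorem}\label{structure}
There is a constant $q_0$ such that, for each prime power $q=p^f\geq q_0$ with $f\geq2$, there is an integer $n_0$ with the following property. Let $G$ be a finite transitive permutation group with socle $N$, and suppose that $[G_\omega,G]\cong\LL_n(q)$ with $n\geq n_0$. Then one of the following holds.
\begin{enumerate}
\item[(i)] $N$ is a semiregular elementary abelian $p$-group, and $G_\omega N$ has codimension less than $n_0$ in $[G_\omega,G]$.
\item[(ii)] $N$ is a transitive minimal normal subgroup and a direct product of at least two non-abelian simple groups, $N_\omega$ projects onto each of them, and $[G_\omega,G]$ is dual to an interval in the subgroup lattice of $G_\omega$.
\end{enumerate}
In particular, $G$ is not almost simple.
\end{theorem}

Case~(i) is realised by $\F_q^n\rtimes\F_q^*$, and case~(ii) by applying Kurzweil's duality construction~\cite{kur} to that group.

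Our starting point is the work of Baddeley, Praeger and Schneider~\cite{bps}. They translated invariant Cartesian decompositions into configurations of subgroups above a point stabiliser, and found that a transitive simple group admits such a configuration with at most three members. Their subgroups factorise the group. Theorem~\ref{structure} is a rigidity statement of the same kind in which no factorisation is assumed, and only the shape of the lattice is given.

Which shapes occur is the finite lattice representation problem. P\'alfy and Pudl\'ak~\cite{pp} showed that all finite lattices are congruence lattices of finite algebras if and only if all are intervals in finite subgroup lattices. Reductions to questions about simple groups were found by Baddeley and Lucchini~\cite{bl}, B\"orner~\cite{bor} and Aschbacher~\cite{a08}; see~\cite{pal} for a survey. A negative solution appeared in a recent preprint of OpenAI~\cite{oai}. The lattice constructed there is assembled from `fenced' intervals, which are non-modular, and this is what excludes abelian and intransitive normal subgroups. That preprint passes to algebras through the global equivalence of~\cite{pp}, without identifying a lattice that fails in both senses. As far as we know, no modular counterexample was known.

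In a modular interval the normal subgroups just mentioned do occur, so we have to classify representations instead of excluding them. We use no result of~\cite{oai}, but several ingredients appear there first. These are the use of Ramsey theory with the theorems of Larsen--Pink, Landazuri--Seitz and Seitz to bound chains in simple groups, and the gluing of extensions of a homomorphism. The analysis of non-abelian socles follows~\cite{bl,a08,pal}, and the lattice construction is that of Hall and Dilworth~\cite{hd}.

Sections~\ref{proj} and~\ref{local} treat projective intervals in arbitrary finite groups. Section~\ref{simple} contains the main work, on simple groups. Theorem~\ref{structure} is proved in Section~\ref{global} and Theorem~\ref{main} in Section~\ref{glue}. We rely on the classification of finite simple groups, and we do not estimate $q_0$ or $n_0$. Groups are finite unless they are called algebraic, and $J^\infty$ is the last term of the derived series of $J$.

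\section{Projective intervals}\label{proj}

Until Section~\ref{glue} we fix $q=p^f\geq q_0$ with $f\geq2$. The absolute constant $q_0>4$ is determined by the counting arguments of Section~\ref{simple}.

An interval $[H,G]$ is \emph{projective of dimension $n$} if it is isomorphic to $\LL_n(q)$. Its subintervals are projective too. We speak of the dimension and codimension of its members, and of points, lines and hyperplanes. The $q+1$ hyperplanes containing a member of codimension~$2$ form a \emph{pencil}. To \emph{raise the bottom} is to replace $H$ by another member.

We write $C_X$ for the core of $H$ in a member $X$. The types defined below for $G$ are applied to a member $X$ by passing to $[H/C_X,X/C_X]$.

\begin{lemma}\label{normal}
Let $[H,G]$ be projective of dimension $n\geq2$, with $C_G=1$.
\begin{enumerate}
\item[(i)] If $J\trianglelefteq G$ and $HJ\neq G$, then $H\cap J=1$ and $X\cap J\trianglelefteq G$ for all $X\in[H,HJ]$.
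\item[(ii)] If $M$ is minimal normal and $HM\neq G$, then $HM$ is a point. The complements to $M$ containing $H$ are the hyperplanes not containing $M$.
\item[(iii)] An abelian minimal normal subgroup $M$ satisfies $HM\neq G$, and is a $p$-group of order at least $q$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $Y$ is a point outside $HJ$, then $\gen{X,Y}\cap HJ=X$ by modularity, so $Y$ normalises $X\cap J$. Such points generate $G$. This gives (i), and (ii) follows.

If $M$ is abelian and $HM=G$, then $H$ is maximal, contrary to $n\geq2$. Hence the cocycles $G/M\to M$ vanishing on $H$ form a group of order $q^{n-1}$, and $M$ is a $p$-group. In a line through $HM$ there are $q$ such cocycles, and each is determined by its value at one element outside $H$. So $|M|\geq q$.
\end{proof}

\begin{proposition}\label{types}
Let $[H,G]$ be projective of dimension at least~$3$, with $C_G=1$, and let $N$ be the socle of $G$. Then $G$ has one of the following types.
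\begin{enumerate}
\item[(A)] $N$ is an elementary abelian $p$-group, and all minimal normal subgroups are isomorphic $G$-modules.
\item[(B)] $N$ is a non-abelian minimal normal subgroup and $HN$ is a point.
\item[(C)] $N$ is a non-abelian minimal normal subgroup and $HN=G$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $M\neq M'$ be minimal normal subgroups. Suppose that $HM=G$, and take a hyperplane $K$ not containing $M'$. Then $K\cap M$ is normalised by $KM'=G$ and $K=H(K\cap M)$, so $K\in\{H,G\}$, which is absurd.

Thus $HM$ and $HM'$ are points, and $H\cap MM'=1$ by Lemma~\ref{normal}(i). So the two points are distinct. A third point of their line meets $MM'$ in a non-trivial normal subgroup of $G$ that intersects $M$ and $M'$ trivially. Hence $M$ and $M'$ are abelian and isomorphic. Now apply Lemma~\ref{normal}.
\end{proof}

We use the term `type C' in dimensions $1$ and $2$ as well. In types A and B let $K$ be any complement of $HN$ in the lattice. Then $G=N\rtimes K$. The subgroup $\cent KN$ is normal in $G$, hence trivial, so $K$ is faithful on every minimal normal subgroup $M$ of $G$. The points below $HN$ are the subgroups $HM$.

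\begin{lemma}\label{complement}
Let $G$ have type {\rm A} or {\rm B}, with $C_G=1$, and let $H<Y\leq K$.
\begin{enumerate}
\item[(i)] Every non-trivial normal subgroup of $Y$ supplements $H$. Hence $Y$ has type {\rm C} if $\dim Y\geq3$, and $C_X=1$ for all members $X\neq H$ of $[H,G]$.
\item[(ii)] In type {\rm A}, let $X$ be a hyperplane of $Y$ and $J$ a minimal normal subgroup of $Y$. Then $J$ is non-abelian, and $X\cap J$ is the product of its intersections with the simple factors of $J$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a minimal normal subgroup $M$ of $G$.

(i) As $Y$ is faithful on $M$, the group $H$ is core-free in $YM$. Suppose that $1\neq J\trianglelefteq Y$ and $HJ\neq Y$. By Lemma~\ref{normal}(i), $HJ\cap JM$ is normal in $YM$. It contains $J$ and meets $M$ trivially, so $J$ centralises $M$, a contradiction. For the last assertion, note that every point is some $HM$ or lies in some $K$.

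(ii) Some hyperplane of $YM$ avoids $M$ and meets $Y$ in $X$. It defines a cocycle $\delta\colon Y\to M$ with zero set $X$. The module $M$ is faithful for $Y$ and irreducible for $H$, so $J$ is not a $p$-group and $\cent MJ=0$. If $\delta|_J$ were the coboundary of $m$, then $m$ would be non-zero and unique, hence fixed by $X$. This would give $|M|=p$, against Lemma~\ref{normal}(iii).

So $H^1(J,M)\neq0$, and $J=S_1\times\dots\times S_l$ is non-abelian. By inflation--restriction, an irreducible $J$-module on which two factors act non-trivially has zero first cohomology. Clifford's theorem now gives $M=\bigoplus[M,S_i]$, with $S_j$ centralising $[M,S_i]$ for $j\neq i$. As $S_i$ is perfect, $\delta(S_i)\subseteq[M,S_i]$. Thus $\delta(s_1\cdots s_l)=\sum\delta(s_i)$ vanishes only if every summand does.
\end{proof}

Now let $G$ have type C, with $C_G=1$ and $N=T_1\times\dots\times T_k$. The map $X\mapsto X\cap N$ identifies $[H,G]$ with the lattice of $H$-invariant subgroups of $N$ containing $H\cap N$. Put $A=\norm H{T_1}$, and let $\varphi\colon A\to\Aut(T_1)$ be its action. For an $A$-invariant subgroup $R\leq T_1$, let $R^k$ be the product of its $H$-conjugates. A subgroup of $N$ projecting onto each $T_i$ is \emph{subdirect}. By Scott's lemma it is a direct product of \emph{strips}, that is, of diagonal subgroups with disjoint supports.

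We call $G$ \emph{regular} if $H\cap N=1$. Suppose that it is not. For a member $X$, let $\pi(X)=HR^k$, where $R$ is the projection of $X\cap N$ to $T_1$. Put $P=\pi(H)=HD^k$. No proper subdirect subgroup contains $D^k$. So $\pi$ fixes the hyperplanes containing $P$, and also their intersections. Therefore
\begin{equation}\label{closure}
\pi(X)=\gen{X,P}.
\end{equation}
We say that $G$ has \emph{product type} if $P=H$, is \emph{diagonal} if $P=G$, and is \emph{mixed} otherwise.

Suppose that $G$ is diagonal, and let $B$ be the stabiliser in $H$ of the strip of $H\cap N$ involving $T_1$. The members of $[H,G]$ correspond to the $H$-invariant refinements of the partition into supports. Hence
\begin{equation}\label{dual}
[H,G]\ \text{ is dual to }\ [A,B].
\end{equation}
For $X\neq H$, the group $X\cap N$ is minimal normal in $X$. Its centraliser in $X$ lies in $H$, because $H\cap N$ is self-normalising in $N$. So every normal subgroup of $X$ not in $H$ contains $X\cap N$, and $X$ is diagonal too.

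Call a projective interval \emph{monolithic} if every member $X\neq H$ has type C and is not regular. Call it \emph{pure} if every such member has product type. Both properties pass to subintervals. If $H'>H$ and all members properly containing $H'$ have type C, then $[H',G]$ is monolithic, with the same cores and socles.

The mixed type includes the groups in Lucchini's examples~\cite{luc}. The next lemma is the main reason for taking $q$ non-prime.

\begin{lemma}\label{mixed}
If $G$ is mixed, then $P$ is a point. If moreover $[H,G]$ is monolithic of dimension at least~$3$, then some hyperplane has product type and some hyperplane does not.
\end{lemma}
\begin{proof}
Suppose that $\dim P\geq2$. Raise the bottom to a member meeting $P$ in $H$, so that $P$ becomes a hyperplane of the same dimension. Then $D$ is a maximal $A$-invariant subgroup of $T_1$, so it is self-normalising.

For a point $Y\nleq P$, the group $Y\cap N$ is a product of strips, and $H\cap N=Y\cap D^k$ is a product of diagonal copies of $D$ with the same supports. So the supports do not depend on $Y$. Let $B$ be the stabiliser in $H$ of the first support, and let $\psi_Y\colon B\to\Aut(T_1)$ be its action on the first strip. All the $\psi_Y$ induce the same action on $D$. By~\eqref{dual}, $[A,B]$ is dual to $[Y,G]$, so it is projective of dimension at least~$2$.

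We claim that $Z(D)=1$. Each $X\in[H,P]$ equals $\gen{X,Y}\cap P$, so it meets $N$ in a product of diagonal copies of $D$. If $Z(D)\neq1$, then taking $X=HZ(D)^k$ gives $Z(D)^k(H\cap N)=D^k$, so $D$ is abelian. A non-trivial Sylow subgroup of $D$ is then $A$-invariant and has normaliser $D$ in $T_1$. This contradicts Burnside's transfer theorem.

Hence $\cent{T_1}D=1$, and $\psi_Y(b)=\psi_{Y'}(b)$ whenever the two agree in $\Out(T_1)$. The equalisers of $\psi_Y$ and $\psi_{Y'}$ correspond to the members $\gen{Y,Y'}$, so they intersect in $A$. Thus the quotient of $B$ by the core of $A$ is a section of a direct power of $\Out(T_1)$. Its chief factors therefore have prime order or order~$4$. This contradicts Lemma~\ref{normal}(iii), so $P$ is a point.

For the second assertion, let $X$ be a hyperplane with $P\nleq X$. Then $X\cap N$ is a product of strips and $H\cap N=X\cap D^k$, so $X$ has product type.

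Let $X'=HR^k$ be a hyperplane containing $P$. By~\eqref{closure}, $X\cap R^k$ is a product of diagonal copies of $R$, and $X\cap X'$ is maximal in $X'$. If $1\neq Q\trianglelefteq R$ is $A$-invariant, it follows that $Q^k(X\cap R^k)=R^k$, so $Q=R$. Since $X'$ has type C, the group $R^k$ is then a non-abelian minimal normal subgroup of $X'$. It meets $H$ non-trivially, but $H\cap T_i=1$ for all $i$. So $X'$ does not have product type.
\end{proof}

For a member $X\neq H$ of a monolithic interval, write the socle of $X/C_X$ as a product of $k_X$ copies of a simple group $S_X$. Let $\Delta_X$ be the set of these factors.

\begin{lemma}\label{LX}
In a monolithic interval, each $X\neq H$ has a least normal subgroup $L_X$ not contained in $H$. It is perfect, and
$$X=HL_X=\norm G{L_X},\qquad \cent G{L_X}\leq H,\qquad L_X\leq L_Y\ \text{ if }X\leq Y.$$
Of any two commuting $H$-invariant subgroups of $G$, at least one lies in $H$.
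\end{lemma}
\begin{proof}
A normal subgroup of $X$ not in $H$ covers the socle of $X/C_X$. So does the commutator of two such subgroups. This gives a perfect $L_X$ with $X=HL_X$. If $X\leq Y$, then $X=H(X\cap L_Y)$, so $L_X\leq L_Y$. For $Y=\norm G{L_X}$ we also have $L_Y\leq L_X$, so $Y=X$. Commuting $H$-invariant subgroups $J,J'$ are normal in $HJJ'$, and cannot both contain $L_{HJJ'}$. In particular $\cent G{L_X}\leq H$.
\end{proof}

\begin{lemma}\label{reduce}
Let $G$ have product type, with $C_G=1$, and put $H_1=\varphi(A)$. Then $X=HR^k\mapsto X_1=H_1R$ is an isomorphism from $[H,G]$ to the interval $[H_1,H_1T_1]$ of an almost simple group. If the first interval is pure, so is the second. In that case the socle of $X/C_X$ is a product of $k$ copies of the socle of $X_1/C_{X_1}$.
\end{lemma}
\begin{proof}
The group $E=H_1\cap T_1$ normalises every $A$-invariant subgroup. So a complement of $E$ in the lattice of $A$-invariant overgroups of $D$ is normal in $T_1$. It contains $D\neq1$, so it is $T_1$, and $E=D$. This gives the isomorphism.

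Suppose that $[H,G]$ is pure. A perfect normal subgroup of $R^k$ is the product of its intersections with the factors, so $L_X=L^k$ for some $L\leq R$. Let $Q$ be the core of $D$ in $R$. Then $C_X\cap N=Q^k$, and the socle of $X/C_X$ is $(LQ/Q)^k$.

It remains to show that a normal subgroup $J$ of $X_1$ not containing $L$ lies in $H_1$. We have $(J\cap R)^k\leq H$, so $[J,R]\leq Q$, and $Y_1=H_1J$ normalises $D$. Thus the corresponding member $Y$ satisfies $H\cap N\leq C_Y$. If $Y\neq H$, then $Y$ is regular, as $L_Y\leq N$. So $Y=H$.
\end{proof}

\section{Normal subgroups from local information}\label{local}

Type A and the diagonal type can be recognised from small subintervals. In the next lemma the interval $[H,G]$ itself need not be projective.

\begin{lemma}\label{LG}
Let $H$ be core-free in $G=\gen{Y_1,\dots,Y_m}$, where $H<Y_i$ for all $i$.
\begin{enumerate}
\item[(a)] Suppose that any two of the $Y_i$ are points of a projective interval $[H,K]$ of type {\rm A}, and that $Y_1/C_{Y_1}$ has abelian socle. Then $Y_1=HM$ for an abelian normal subgroup $M$ of $G$.
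\item[(b)] Suppose that any four of the $Y_i$ lie in a diagonal projective interval $[H,K]$. Then $Y_i=HL_i$, where $L_i$ is a minimal normal subgroup of $Y_i$ with at least two non-abelian simple factors. The group $N=\gen{L_1,\dots,L_m}$ is normal in $G$, the quotient $N/Z(N)$ is a direct product of at least two non-abelian simple groups, and $H\cap N\leq L_1Z(N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By Lemma~\ref{complement}(i) all the $Y_i$ have the same core. It is normal in $G$, so it is trivial. By Lemma~\ref{complement}(ii), the socle $M$ of $Y_1$ is normal in each $K$ containing $Y_1$, and hence in $G$.

(b) For a set $I$ of indices put $Y_I=\gen{Y_i:i\in I}$ and $C_I=C_{Y_I}$. Let $L_i$ be the least normal subgroup of $Y_i$ not in $H$, and put $L_I=\gen{L_i:i\in I}$.

Modulo the core of a $K$ containing $Y_i$ and $Y_j$, the group $C_i\cap C_j$ centralises $L_i$ and $L_j$. So it is normal in $Y_{\{i,j\}}$. Hence every $Y_i$ normalises $\bigcap_jC_j$, and this intersection is trivial.

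Let $1\leq|I|\leq3$. For any $j$, choose $K$ containing $Y_I$ and $Y_j$. The image of $L_I$ in $K/C_K$ is a subdirect subgroup of the socle. It is minimal normal in $Y_I/C_K$ and does not lie in $H/C_K$. Hence $L_I\cap C_I\leq C_K\leq C_j$. As $j$ is arbitrary, $L_I\cap C_I=1$. So $L_I$ is a direct power of a simple group $S$. The group $L_0=H\cap L_I$ does not depend on $I$, and $L_0$ and the $L_i$ with $i\in I$ are subdirect in $L_I$. Since $1\neq L_0<L_i$, each $L_i$ has at least two factors.

Let $F$ be a simple factor of $L_i$. For each $j$ write $L_{\{i,j\}}=P_j\times Q_j$, where $P_j$ is the normal closure of $F$. In $L_{\{i,j,l\}}$ the groups $P_j$ and $Q_l$ have disjoint supports, so they commute. Thus $N$ is the product of two commuting subgroups, one containing $F$ and the other containing the remaining factors of $L_i$.

As $N$ is perfect, $N/Z(N)$ has trivial centre. Let $R$ be a directly indecomposable factor of it. By the last paragraph, at most one factor of each $L_i$ has non-trivial image in $R$. So $L_i$ and $L_0$ have the same image, which must be $R\cong S$. Hence $N/Z(N)$ is a power of $S$, in which $L_0$ is subdirect and $L_1$ embeds. Finally $H\cap N$ normalises $L_0$, so it lies in $L_0Z(N)$.
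\end{proof}

\section{Projective intervals in finite simple groups}\label{simple}

\begin{theorem}\label{pure}
The dimension of a pure projective interval is bounded in terms of $q$.
\end{theorem}

By Lemma~\ref{reduce} we may assume that $G$ is almost simple, with socle $S=L_G$. We call such a pure interval \emph{reduced}. The same lemma turns each subinterval $[H,X]$ into a reduced interval with socle $S_X$. Lemma~\ref{LX} is used throughout.

We need the Ramsey theorem of Graham, Leeb and Rothschild~\cite{glr}. Given $j$, $m$ and $c$, if $n$ is large enough then every $c$-colouring of the $j$-dimensional members of $\LL_n(q)$ is constant on those inside some $m$-dimensional member. Dually, if the hyperplanes are coloured, we can raise the bottom so that they all have one colour and the dimension remains large.

\begin{lemma}\label{subfield}
Let $S$ be of Lie type in characteristic $r$, with adjoint algebraic group $\bar G$. Let $X\neq H$ have codimension~$2$. If $X$ contains $O^{r'}(\bar G_\lambda)$ for a Steinberg endomorphism $\lambda$, then $|\bar G_\lambda|$ is bounded by an absolute constant.
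\end{lemma}
\begin{proof}
Apart from finitely many small $\bar G_\lambda$, every finite overgroup of $O^{r'}(\bar G_\lambda)$ in $\bar G$ lies between $O^{r'}(\bar G_{\lambda^s})$ and $\bar G_{\lambda^s}$ for some $s$ \cite[Theorem~1]{bgl}. So $L_Y=O^{r'}(\bar G_{\lambda^{s(Y)}})$ for $Y\geq X$, and we may assume that $s(X)=1$. Distinct hyperplanes $K,K'$ above $X$ meet in $X$ and generate $G$. Hence $s(K)$ and $s(K')$ are coprime, with product $s(G)$. This cannot hold for all pairs in a pencil.
\end{proof}

The \emph{degree} of a simple group is the least dimension of a non-trivial projective representation over any field.

\begin{lemma}\label{degree}
The dimension of a reduced interval is bounded in terms of the degree of $S$.
\end{lemma}
\begin{proof}
We may assume that $S$ is of Lie type and of bounded rank, since otherwise its order is bounded. We use induction on $\dim\bar G$. Take $X$ of codimension~$2$. By Larsen and Pink \cite[Theorems~0.2 and~0.5, and their proofs]{lp}, a finite subgroup of $\bar G$ satisfies one of two alternatives. Either it lies between $O^{r'}(\bar G_\lambda)$ and $\bar G_\lambda$ for some $\lambda$, or each of its non-abelian composition factors has order bounded in terms of the rank or comes from an algebraic group of smaller dimension in characteristic $r$. Apply this to $X\cap S$. By Lemma~\ref{subfield}, $S_X$ has bounded order or comes from a smaller algebraic group. Now reduce $[H,X]$.
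\end{proof}

From now on the dimension is large. Then $S$, and $S_X$ for every $X$ of bounded codimension, are alternating or classical groups of large degree. If $S$ is alternating, $\Omega$ is its natural domain. If $S$ is classical, $V$ is its natural module, of dimension $d$ over a field $F$, and $\bar V$ is its extension to the algebraic closure.

By the O'Nan--Scott theorem~\cite{lps87} and Aschbacher's theorem~\cite{a84,kl}, each hyperplane $K$ has one of the types in Table~\ref{table}. A member of $\C_2$ or $\C_7$ with two factors that $K$ does not interchange is placed in type~2 or type~6, respectively. The type of a hyperplane of $K$ means its type in the reduction of $[H,K]$.

\begin{table}[ht]
\small
\begin{tabular}{|c|l|l|}
\hline
Type & $S$ alternating & $S$ classical\\
\hline\hline
1 & & parabolic\\
2 & intransitive & other members of $\C_1$\\
3 & transitive, $k_K\geq2$ & $\C_2$ or $\C_7$, $k_K\geq2$\\
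4 & transitive, $k_K=1$, $C_K\neq1$ & $\C_2$ or $\C_7$, $S_K$ the alternating top group\\
5 & & $\C_6$\\
6 & & $\C_3$, $\C_4$, or $\C_2$ of type ${\sf GL}_{d/2}.2$\\
7 & & $\C_5$ or $\C_8$\\
8 & almost simple, primitive & $\mathcal S$\\
\hline
\end{tabular}
\medskip
\caption{The types of hyperplanes}\label{table}
\end{table}

A type is \emph{avoidable} if no reduced interval of sufficiently large dimension has all its hyperplanes of that type. By the Ramsey theorem, after raising the bottom of a large reduced interval, all hyperplanes have one type and that type is not avoidable. In the next three proofs we suppose that all hyperplanes have the type in question. It is then enough to bound the size of one pencil by an absolute constant, and $q_0$ is chosen larger than all such constants.

\begin{lemma}\label{t123}
Types $1$, $2$ and $3$ are avoidable.
\end{lemma}
\begin{proof}
\emph{Type 1.} The unipotent radical $Q$ of $K\cap S$ does not contain $L_K$, so it lies in $H$. For another hyperplane $K'$, the group $K\cap K'\cap S=(K\cap K'\cap S)Q$ is therefore parabolic \cite[Proposition~2.1]{dm}. The overgroups of a parabolic subgroup in $S$ form a distributive lattice, so they cannot contain a pencil.

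\emph{Type 2.} Here $K$ is the stabiliser of a non-empty subset or non-zero subspace $U_K$ that $L_K$ fixes pointwise. For subsets, read union for sum and complement for $\perp$. If $S$ is linear, then $K$ stabilises a pair $\{U_K,U_K^\perp\}$ of complementary subspaces, interchanged by a duality in $H$. In that case we define $(\sum U_K)^\perp=\bigcap U_K^\perp$, and use $H\cap{\sf P\Gamma L}(V)$ when speaking of invariant subspaces.

Take independent hyperplanes $K_1,\dots,K_{20}$. Put $X_i=K_1\cap\dots\cap K_i$ and $W_i=U_{K_1}+\dots+U_{K_i}$. The group $L_{X_i}$ fixes $W_i$ pointwise but is not contained in $K_{i+1}$. So the $W_i$ increase strictly.

Let $W=W_{10}$. No parabolic subgroup is normalised by $H$, since it would lie in a hyperplane of type~1. So $W\cap W^\perp$ is trivial, or is a non-singular point in characteristic~$2$. The natural perfect subgroups supported on $W$ and on $W^\perp$ commute and are $H$-invariant. One of them therefore lies in $H$. But each leaves invariant at most one proper non-trivial part of its support, whereas $H$ preserves $W_1,W_2\subset W$ and $W_{11}^\perp,W_{12}^\perp\subset W^\perp$.

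\emph{Type 3.} Here $L_K$ is a product of $k_K\geq2$ components. The group $K$, and hence $H$, permutes them transitively and induces at least $\Alt(k_K)$. By Lemma~\ref{reduce}, for $H<Y\leq X$ there are natural $H$-equivariant surjections $\Delta_Y\to\Delta_X$, compatible with composition. Thus a hyperplane $K\geq X$ gives a maximal $X$-invariant partition of $\Delta_X$, with $k_K$ parts of size $k_X/k_K$.

We first show that the pencil above a member $X$ of codimension~$2$ gives at most $c$ partitions, for an absolute constant $c$. Suppose that one of them, from $K$, has parts of size at least~$5$. Then $X$ has type~3 in $K$. By the solubility of $\Out(S_K)$, the intersection of $X$ with a component of $L_K$ is transitive on one part, and it fixes the other parts pointwise. Every $X$-invariant partition is then comparable with this one, so all the partitions coincide.

So let all parts have size at most~$4$. We may assume that $k_X>40$, so that $k=k_K\geq11$. A part for $K'$ has at most $4k<\binom k2$ images under $X$, and it meets at most four parts for $K$. As $X$ induces at least $\Alt(k)$, it meets only one. Again the partitions coincide.

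Now fix $Y\neq H$ of codimension~$3$. The hyperplanes above $Y$ are the points of a projective plane, whose lines are the pencils. Group them into classes according to the partition they give on $\Delta_Y$. Suppose that every class lies in a pencil. Each pencil then contains at least $q+1-c$ hyperplanes whose class lies in it and in no other pencil. There are as many pencils as hyperplanes, so $q\leq c$, a contradiction.

Hence three independent hyperplanes $K_1,K_2,K_3$ give the same partition. Number their components $E_{a,i}$ ($1\leq a\leq3$, $1\leq i\leq k$) according to its parts. For $a\neq b$, the group $\prod_i(E_{a,i}\cap E_{b,i})$ is normal in $K_a\cap K_b$. It covers the socle of $Y/C_Y$, because $[L_Y\cap E_{a,i},L_Y\cap E_{b,i}]$ covers the $i$th part. So it contains $L_{K_a\cap K_b}$. These three groups generate $S$. Therefore the subgroups
$$Q_i=\gen{E_{a,i}\cap E_{b,i}:a\neq b}$$
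generate $S$. They are non-trivial. They commute with one another, since any two pairs $\{a,b\}$ share an index. This contradicts the simplicity of $S$.
\end{proof}

\begin{lemma}\label{t45}
Types $4$ and $5$ are avoidable.
\end{lemma}
\begin{proof}
\emph{Type 4, $S$ alternating.} If $K$ is imprimitive, then $H$ contains the even permutations in its base group. These preserve no block system that is not coarser than or equal to the system of $K$. So at most one hyperplane is imprimitive, and we raise the bottom to exclude it. Then $H$ is primitive, so it has at most two minimal normal subgroups. Each $K$ has a minimal normal subgroup inside $C_K$, and is its normaliser. This subgroup is a product of minimal normal subgroups of $H$. So there are at most three hyperplanes.

It follows that a large reduced interval with alternating socle has a hyperplane of type~8.

\emph{Type 4, $S$ classical.} Here $C_K\neq1$, since it contains the base group. Choose $K$ with $|C_K|$ least. As $S_K$ is alternating, some hyperplane $X$ of $K$ has $X/C_K$ almost simple, so $C_X=C_K$. Another hyperplane $K'$ above $X$ has $C_{K'}\leq C_X$, and so $C_{K'}=C_K$. Then $C_K$ is normal in $G$, a contradiction.

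\emph{Type 5.} Here $d=\ell^m$ for a prime $\ell$. The group $K\cap S$ has a normal subgroup $E_K\leq H$ of order $\ell^{2m}$, which is self-centralising in $S$ and is the natural module for $S_K$. For $K'\neq K$, the $\ell$-group $E_{K'}$ is normal in $K\cap K'$ and acts non-trivially on $E_K$. So $K\cap K'$ is reducible on $E_K$. Thus all hyperplanes of $K$ have type~1 or~2, contrary to Lemma~\ref{t123}.
\end{proof}

\begin{lemma}\label{t67}
Types $6$ and $7$ are avoidable.
\end{lemma}
\begin{proof}
\emph{Type 6.} For a member $Y\neq H$, let $\A_Y$ be the algebra of endomorphisms of $V$ commuting with the perfect preimage of $L_Y$. For a hyperplane $K$ we have $L_K=\cent S{\A_K}^\infty$, so distinct hyperplanes have incomparable algebras. There are two possibilities. The algebra $\A_K$ may be commutative, of prime dimension, and stable under the adjoint map if $V$ carries a form. Otherwise it is a full matrix algebra, spanned by the preimage of $\cent S{L_K}$. We may assume that the same possibility holds for all $K$.

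Fix $K$, and choose a hyperplane $X$ of $K$ of type 6, 7 or~8. For $K'$ in the pencil above $X$ we have $\A_{K'}\subseteq\A_X$. The group $U=\cent S{L_X}\leq H$ normalises $\A_{K'}$. We are done if $|\A_X|$ is bounded, so assume that it is large.

Suppose that $X$ has type 7 or~8. Then $L_X$ is absolutely irreducible on the natural module of $L_K$. Since $\A_X\neq\A_K$, the algebra $\A_K$ is commutative, of prime dimension $\ell$, and the $\ell$ constituents of $\bar V$ for $L_K$ become isomorphic on $L_X$. So $V=W\otimes M$ with $\dim M=\ell$, and each $\A_{K'}$ is a maximal commutative semisimple subalgebra of $\A_X=\End(M)$. In particular $U$ is soluble.

On the other hand, modulo scalars, $U$ contains ${\sf SL}(M)$, or ${\sf SU}(M)$, or a subgroup of index at most~$4$ in the isometry group of a non-degenerate symmetric or alternating form on $M$. Hence $\ell=2$, the form is symmetric but not alternating, and $F$ is large. In characteristic~$2$ the group $U$ then contains a large unipotent subgroup, which cannot normalise $\A_K$. In odd characteristic it contains a large group of rotations. Their squares centralise $\A_{K'}$ and so span it. Thus $K'$ is unique.

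Suppose that $X$ has type~6. Let $Z$ be the centre of $\A_X$. Its dimension is a product of at most two primes. It is a field, or a product of two fields interchanged by the adjoint map. So it has at most three adjoint-stable subalgebras of prime dimension, and we are done if $\A_X=Z$.

Otherwise one of the two steps is a tensor decomposition. Then $U^\infty$ is the classical group on the multiplicity space, which is not a two-dimensional orthogonal group. As $|\A_X|$ is large, $U^\infty$ is a product of one or two quasisimple groups, with commutant $Z$ in $\A_X$. A commutative $\A_{K'}$ is centralised by $U^\infty$, so it lies in $Z$. If $\A_{K'}$ is not commutative, then the normal subgroup $\cent S{L_{K'}}$ of $U$ does not centralise $U^\infty$. It therefore contains a component of $U$, and $K'$ is the normaliser of the product of those it contains. Again the pencil is bounded.

\emph{Type 7.} Fix $K$, and choose a hyperplane $X$ of $K$ of type 7 or~8. Then $L_X$ is absolutely irreducible on $V$. In characteristic~$2$ it preserves at most one quadratic form with a given polarisation. So at most one $K'$ above $X$ is an orthogonal subgroup of a symplectic group.

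Every other $K'$ has $L_{K'}=\cent S\tau^\infty$, where $\tau$ is a field, graph or graph-field automorphism of prime order that is not induced by a linear map. By Schur's lemma, $\cent{\Aut(S)}{L_X}$ embeds in the product of a cyclic group and a group of order~$2$. So, if the pencil has more than five members, two of them have commuting automorphisms $\tau,\tau'$ of distinct odd prime orders. Then $\tau'$ acts on $\cent S\tau$ as a field automorphism \cite[Proposition~4.9.1]{gls}. Hence $X$ contains a subfield subgroup, contrary to Lemma~\ref{subfield}.
\end{proof}

For type~8 we use the following results, with all degrees large.

\begin{enumerate}
\item[(F1)] A subgroup $K$ of type~8 has $|K|<4^{|\Omega|}$ in the alternating case~\cite{ps}. In the classical case, either $|K|<|F|^{3d}$, or $S_K$ is alternating on at most $d+2$ points~\cite{lie}. In particular $\log|K|/\log|G|$ tends to $0$ as the degree of $S$ grows.
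\item[(F2)] A non-trivial projective representation of a classical group $S$ in non-defining characteristic has dimension at least $|F|^{d/3}$~\cite{ls}. In defining characteristic, an absolutely irreducible one is a twist of $V$ or $V^*$, or has dimension at least $d^2/3$ \cite[\S5.4]{kl}.
\item[(F3)] Let $\bar Y$ be a classical algebraic group with natural module $W$. An embedding in $\bar Y$ of a finite group of Lie type in the same characteristic, irreducible on $W$, extends to the algebraic group \cite[Theorem~1]{st}. Let $\bar X<\bar Y$ be simple of large rank and irreducible on $W$, where $W$ is not a twist of its natural module or of the dual. Suppose that $\bar X$ is irreducible on a non-trivial tensor-indecomposable $\bar Y$-module other than a twist of $W$ or $W^*$. Then $\bar X$ is of linear type, and $W$ is, up to twist and duality, the symmetric or alternating square of its natural module \cite[Theorem~1 and Table~1]{sei}. The additional family found in~\cite{ct} is reducible on $W$.
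\end{enumerate}

\begin{proof}[Proof of Theorem~$\ref{pure}$]
Divide type~8 into four subtypes:
\begin{enumerate}
\item[(a)] $S_K$ is alternating;
\item[(b)] $S_K$ is classical, and $S$ is alternating or has a different characteristic;
\item[(c)] $S_K$ and $S$ have the same characteristic, and $\bar V$ is tensor indecomposable for $S_K$;
\item[(d)] $S_K$ and $S$ have the same characteristic, and $\bar V$ is tensor decomposable for $S_K$.
\end{enumerate}
Raising the bottom repeatedly, we obtain almost simple members
$$H<K_0<K_1<\dots<K_9=G,$$
each a hyperplane of the next, with $\dim K_0$ large. We arrange that, for $i\geq1$, all hyperplanes of $[H,K_i]$ have one subtype, called the subtype of level $i$. Let $S_i$ be the socle of $K_i$. Let $d_i$ be the size of its natural domain or the dimension of its natural module $V_i$.

If $S_i$ is alternating and $i\geq1$, then $H$ is primitive. If $S_i$ is classical, then $H\cap{\sf P\Gamma L}(V_i)$ is irreducible. Indeed, otherwise $H$ would stabilise a subspace or a pair of subspaces, whose full stabiliser is too large for~(F1). In both cases $|H|\geq d_i$.

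\emph{No level $i\geq4$ has subtype {\rm(b)}.} Suppose that one does, and let $F$ and $d$ be the parameters of $S_{i-1}$. Then $|H|\geq d_i\geq|F|^{d/3}$ by~(F2). Applying (F1) twice gives $|K_{i-3}|<|F|^{3d}$, and applying it once more gives $|K_{i-4}|<|F|^{d/3}$. This is a contradiction.

\emph{The groups $S_3,S_4,S_5$ are not all alternating.} Suppose that they are. As $K_3$ is transitive on the domain of $S_5$, we have $K_4=K_3B$ for a point stabiliser $B$ in that action. Since $K_3$ is primitive on $d_4$ points, \cite[Theorem~D]{lps90} shows that $B$ is the stabiliser of a $t$-subset with $2\leq t\leq5$, and that $K_3$ is $t$-homogeneous. But a large alternating group has no $2$-homogeneous action except its natural one.

Hence $S_5,\dots,S_9$ are classical groups of one characteristic.

\emph{For $5\leq j<i$, the group $S_j$ is absolutely irreducible on $V_i$.} By Clifford's theorem, $\bar V_i$ is a sum of $e$ homogeneous components for $S_j$. Each consists of $\mu$ copies of a module of large dimension $w$. The centraliser of $S_j$ in $S_i$ lies in $K_j$, so it is trivial. Hence $\mu\leq4$.

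Let $J=\cent{S_i}{\End_{S_j}(V_i)}^\infty$, and let $F$ be the field of $V_i$. This $H$-invariant group is built from the classical groups on the constituents, so
$$\log_{|F|}|J|\geq ew^2/3\geq d_iw/12>3d_i.$$
By (F1), $HJ$ lies in no hyperplane of $K_i$. So $J=S_i$ and $e\mu=1$.

\emph{Levels $8$ and $9$ do not have subtype {\rm(c)}.} Suppose that level $i\geq8$ does. Apply (F3) to the algebraic group of $S_{i-1}$ and the module $\bar V_i$, taking the subgroups $S_j$ for $j=i-2$ and $j=i-3$. We get $d_{i-1}=d_j(d_j\pm1)/2$ for both values of $j$. This is impossible, as $d_{i-2}\geq d_{i-3}^2/3$ by~(F2).

So levels $8$ and $9$ have subtype~(d). For a hyperplane $K$ of subtype~(d), the decomposition $\bar V=W_1\otimes\dots\otimes W_e$ given by Steinberg's tensor product theorem is canonical. Hence $K$ normalises the group of rational points of the product of the classical groups on the $W_j$. As $K$ is maximal and almost simple, the $W_j$ are twists of the natural module of $S_K$ or of its dual. Moreover, the Frobenius map of $S$ permutes the subalgebras $\End(W_j)$ in one cycle, the number $e$ is prime, and $K$ is the stabiliser of this set of subalgebras.

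Applying this at levels $9$ and $8$, we see that $\bar V_9$ is a tensor product of $ee'$ twists of natural or dual modules for $S_7$. Here $e$ and $e'$ are prime, and the Frobenius map permutes the factors in one cycle.

Let $K'$ be any hyperplane of $G$ above $K_7$. Its tensor factors are irreducible for $S_7$. By the uniqueness in Steinberg's theorem and \cite[(1.6)]{sei}, each of them is a product of some of these $ee'$ factors. So $K'$ is determined by a partition of the cycle into a prime number of blocks. There are at most two such partitions, but there are $q+1$ choices for $K'$. This contradiction completes the proof.
\end{proof}

\section{Transitive groups with a projective lattice of block systems}\label{global}

In this section `bounded' means bounded in terms of $q$.

\begin{lemma}\label{nodiag}
A monolithic interval with no diagonal member of dimension~$4$ has bounded dimension.
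\end{lemma}
\begin{proof}
No member of dimension at least~$4$ is diagonal, since this property passes downwards. By the Ramsey theorem, a large interval has a large member inside which the type (product, diagonal or mixed) depends only on the dimension. By Lemma~\ref{mixed}, no member of dimension at least~$3$ inside it is mixed. Raising the bottom to dimension~$3$ gives a large pure interval, contrary to Theorem~\ref{pure}.
\end{proof}

\begin{lemma}\label{AB}
In types {\rm A} and {\rm B}, the codimension of $HN$ is bounded. So type {\rm B} occurs only in bounded dimension. If $G$ has type {\rm A}, then so does every member of sufficiently large dimension.
\end{lemma}
\begin{proof}
Let $K$ be a complement of $HN$, and take $H'\leq K$ of dimension~$2$. By Lemma~\ref{complement}(i), $[H',K]$ is monolithic. By Lemma~\ref{nodiag} it suffices to show that it has no diagonal member $X$ of dimension~$4$. In type A this follows from Lemma~\ref{complement}(ii).

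In type B, the interval $[H',XN]$ has dimension~$5$. Its hyperplanes not containing $N$ are complements to $N$, so they are diagonal, like $X$. Choose five independent points, any four of which span such a hyperplane. Lemma~\ref{LG}(b) gives a normal supplement to $H'$ in $XN$ that is a product of simple groups modulo its centre. Since $N$ is the unique minimal normal subgroup of $XN$, this supplement is $N$. But $H'N\neq XN$.

For the last assertion, a member of large dimension contains a point below $HN$, and so it has an abelian normal subgroup not contained in $H$.
\end{proof}

\begin{proposition}\label{AS}
If $G$ is almost simple with $C_G=1$, or has product type, or is mixed, then $[H,G]$ has bounded dimension.
\end{proposition}
\begin{proof}
By Lemmas~\ref{mixed} and~\ref{reduce} we may assume that $G$ is almost simple. Fix $m\geq3$ so large that Lemma~\ref{AB} applies to members of dimension at least $m$. By Lemma~\ref{LG}(a), some member $U$ of dimension $m$ does not have type A. Then every member containing $U$ has type C, so $[U,G]$ is monolithic.

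By Lemma~\ref{LG}(b), some member $U'$ of dimension~$4$ in $[U,G]$ is not diagonal. So no $X\geq U'$ is diagonal over $U$. By Lemma~\ref{mixed} and~\eqref{closure}, no member of dimension at least~$2$ in $[U',G]$ is diagonal over $U'$. Now apply Lemma~\ref{nodiag}.
\end{proof}

\begin{proposition}\label{regular}
If $G$ is regular of type {\rm C}, then $[H,G]$ has bounded dimension.
\end{proposition}
\begin{proof}
Let the dimension $n$ be large. For each point $Y$, the interval $[Y,G]$ is diagonal, by Proposition~\ref{AS}. So all non-trivial $H$-invariant subgroups of $N$ are subdirect, and $\varphi(A)$ normalises no proper non-trivial subgroup of $T=T_1$. As in the O'Nan--Scott theorem~\cite{lps88}, it follows that $\varphi(A)$ contains the inner automorphisms.

The $H$-invariant subdirect subgroups correspond, with order reversed, to the pairs $(B,\psi)$ such that $A\leq B\leq H$ and $\psi\colon B\to\Aut(T)$ extends $\varphi$; see~\cite{pal}. The poset of these extensions is therefore $\LL_n(q)$ with its top removed. For each of its members, $[A,B]$ is projective.

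Let $(B,\psi)$ be maximal. By Lemma~\ref{AB} and Proposition~\ref{AS}, $[A,B]$ has type A, is diagonal, or is regular. Replace $(A,\varphi)$ by a point of the poset, and keep only the extensions above it. Now every maximal $[A,B]$ has type A or is diagonal. Both properties pass to large members, so the same one holds for all maximal extensions.

Let $(Y_i,\psi_i)$ be the points of the poset. They have no common extension. Let $C$ be the core of $A$ in the group $G^*$ generated by the $Y_i$. If $\varphi(C)\neq1$, then $C\cap\ker\varphi=C\cap\ker\psi_i$ is normal in every $Y_i$. The action of $G^*$ on the socle $T$ of $C/(C\cap\ker\varphi)$ is then a common extension. So $\varphi(C)=1$, and we may assume that $C=1$.

In type A, Lemma~\ref{LG}(a) gives an abelian normal subgroup $M$ of $G^*$ with $AM=Y_1$, after renumbering. Every extension defined on $M$ kills it. So a maximal extension $(B,\psi)$ not above $(Y_1,\psi_1)$ has $B\cap M=1$. It extends to $BM$, which is a contradiction.

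In the diagonal case, Lemma~\ref{LG}(b) gives subgroups $L_i$ generating a normal subgroup $N^*$, with $G^*=AN^*$. The images of the $\psi_i$ are almost simple, so $\psi_i(L_i)=1$, and $\varphi$ kills $A\cap Z(N^*)$. Since $A\cap N^*$ normalises the subdirect subgroup $A\cap L_1$ of $N^*/Z(N^*)$, it equals $(A\cap L_1)(A\cap Z(N^*))$. Thus $\varphi(A\cap N^*)=1$. Extending $\varphi$ trivially on $N^*$ gives a common extension, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{structure}$]
Put $H=G_\omega$. For large $n$, Proposition~\ref{types}, Lemma~\ref{AB} and Propositions~\ref{AS} and~\ref{regular} leave two cases. Either $G$ has type A and $HN$ has bounded codimension, which gives~(i). Or $G$ is diagonal, and \eqref{dual} gives~(ii).
\end{proof}

\section{A modular lattice with no finite representation}\label{glue}

Let $X$ be a maximal subgroup of $Y$. We define the \emph{characteristic} of the pair $X<Y$ recursively, in terms of the primitive group induced on the cosets of $X$. If its socle is an abelian $\ell$-group, the characteristic is $\ell$. If it is diagonal, the characteristic is that of the pair $A<B$ in~\eqref{dual}, provided that this is defined. In all other cases it is undefined.

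Call a covering pair in a lattice \emph{extreme} if it contains the top or the bottom element.

\begin{proposition}\label{char}
Let $q=p^f$ and $n\geq n_0$ be as in Theorem~$\ref{structure}$, and let $[H,G]\cong\LL_n(q)$. Then some extreme covering pair has characteristic $p$, and no covering pair has any other characteristic.
\end{proposition}
\begin{proof}
We use induction on $|G|$, and assume that $C_G=1$.

Suppose that $G$ has type A. A covering pair $X<Y$ with $X\cap N<Y\cap N$ has characteristic $p$. This applies to $X<G$ for any hyperplane $X$ not containing $N$. If $X\cap N=Y\cap N$, then the pair induces the same primitive group as a pair in $[H,K]$. By Lemma~\ref{complement}(ii) its characteristic is undefined.

Suppose that $G$ is diagonal. A covering pair $X<Y$ corresponds under~\eqref{dual} to a covering pair $B_Y<B_X$ of $[A,B]$, and extreme pairs correspond to extreme pairs. The group $Y$ is diagonal over $X$, and the simple factors of its socle are the strips of $Y\cap N$. The group induced on those involved in one strip of $X\cap N$ is $B_X$ acting on the cosets of $B_Y$. So the two pairs have the same characteristic, and we apply induction to $B$.
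\end{proof}

The next lemma provides the gluing.

\begin{lemma}\label{attach}
Let $L$ and $P$ be finite modular lattices. Suppose that $b$ is the only upper cover of $a$ in $L$, and let $e$ be an atom of $P$. Then there is a finite modular lattice that has $L$ as an ideal, and has an interval isomorphic to $P$ in which $a<b$ corresponds to $0<e$. Every element of the new lattice above some $x\in L$, but not in $L$, lies above $x\vee a$.
\end{lemma}
\begin{proof}
The set $Q=\{(x,y)\in P\times[b,1]: y=b\text{ or }x\geq e\}$ is a sublattice of $P\times[b,1]$, so it is modular. Its ideal below $(e,1)$ is isomorphic to the filter $[a,1]=\{a\}\cup[b,1]$ of $L$. Identifying the two gives a modular lattice~\cite{hd}. The required interval is $P\times\{b\}$, and all new elements lie above $a$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{main}$]
Choose $q,n$ and $q',n'$ as in Theorem~\ref{structure}, with $q$ and $q'$ powers of different primes $p$ and $p'$. Start with $L=\LL_n(q)$, and apply Lemma~\ref{attach} with $P=\LL_{n'}(q')$ to each hyperplane of $L$ in turn. The remaining hyperplanes still have the top of $L$ as their only upper cover, so the process can continue. Then apply the dual construction to each point of $L$.

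We obtain a finite modular lattice $\Lambda$ with an interval $L$, in which every extreme covering pair of $L$ is also a covering pair of an interval isomorphic to $\LL_{n'}(q')$.

Suppose that $\Lambda$ is an interval in the subgroup lattice of a finite group. By Proposition~\ref{char}, some extreme pair of $L$ has characteristic $p$. The same proposition, applied to the interval attached at that pair, gives $p=p'$. This is a contradiction.

Now suppose that $\Lambda$ is an interval in the congruence lattice of a finite algebra. We use tame congruence theory \cite[Chapters~1,~2 and Corollary~5.2]{hm}. The traces of a covering pair $\gamma<\delta$ are polynomially isomorphic. So the permutation group induced by the unary polynomials on a trace, modulo $\gamma$, is an invariant of the pair.

Let $[\alpha,\beta]$ be one of our projective intervals. It is a simple tight lattice, so $(\alpha,\beta)$ is tame. Let $\Sigma$ be an $(\alpha,\beta)$-trace, taken modulo $\alpha$. Every unary polynomial of $\Sigma$ is constant or a permutation, and restriction maps $[\alpha,\beta]$ isomorphically onto its congruence lattice. Thus $[\alpha,\beta]$ is the lattice of invariant partitions of a permutation group $\Gamma$ on $\Sigma$.

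This group is transitive. If not, the interval above the orbit partition is a full partition lattice, so there are exactly two orbits. The interval below it is directly indecomposable, so one orbit is a fixed point. Then only the top element fails to lie below the orbit partition, which is impossible in a projective geometry of dimension at least~$2$.

Let $\gamma<\delta$ be a covering pair in $[\alpha,\beta]$. Restriction is injective, so an $(\alpha,\beta)$-minimal set is also $(\gamma,\delta)$-minimal. The $\delta$-classes in $\Sigma$ therefore come from $(\gamma,\delta)$-traces. The invariant group of the pair is the group induced by the stabiliser in $\Gamma$ of one such class on the $\gamma$-classes it contains. This is the primitive group of the corresponding covering pair of subgroups of $\Gamma$.

So the characteristic of a covering pair of congruences does not depend on the projective interval in which it is viewed. Proposition~\ref{char} gives $p=p'$ as before.
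\end{proof}

\end{document}
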